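\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\MM}{\mathbb M}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\OO}{{\rm O}}
\newcommand{\oo}{{\rm o}}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathfrak e}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\begin{abstract}
Fyodorov, Hiary and Keating predicted that the large values of $\log|\zeta|$ in a typical short interval of the critical line are those of a log-correlated Gaussian field. We prove this principle unconditionally, up to a bounded shift, for every subset of the interval and every weight. More precisely, the tail distribution of
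$$
\sup_{|h|\leq 1}\big(\log|\zeta(\tfrac12+\ii t+\ii h)|+\varphi(h)\big),\qquad T\leq t\leq 2T,
$$
agrees with its Gaussian counterpart up to a factor $1\pm\e$, a shift $C(\e)$ and an error $(\log T)^{-1/3}$, uniformly in the function $\varphi$. This rests on a version of Kahane's convexity inequality for $\zeta$ itself. Besides the known tightness of the maximum, it gives exact limit theorems on the critical line: Radziwi\l\l's conjecture that Selberg's theorem persists for all deviations $\oo(\log\log T)$, and the Fyodorov-Hiary-Keating limit law on Cantor sets of vanishing dimension.
\end{abstract}

\title{Gaussian Universality for the Extremes of the Riemann Zeta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\tau$ be uniformly distributed in $[T,2T]$. In their study of the large values of the Riemann zeta function, Fyodorov-Hiary-Keating \cite{FHK} and Fyodorov-Keating \cite{FK} were led to the following prediction.

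\begin{conjecture}[Fyodorov-Hiary-Keating]\label{conj}
As $T\to\infty$, the random variable
$$
\max_{|h|\leq1}\log|\zeta(\tfrac12+\ii\tau+\ii h)|-\log\log T+\tfrac34\log\log\log T
$$
converges in law, and the limiting distribution function satisfies $1-F(y)\sim Cye^{-2y}$ as $y\to\infty$.
\end{conjecture}

The conjecture is one instance of a broader belief. As far as large values are concerned, it should be possible to replace $\log|\zeta(\frac12+\ii\tau+\ii h)|$ by the Gaussian field
\begin{equation}\label{eq:G}
G(h)=\re\sum_{p\leq T}\frac{\xi_p}{p^{1/2+\ii h}},
\end{equation}
where the $\xi_p$ are independent standard complex Gaussians. On $[-1,1]$ its covariance is $\frac12\log\min(\log T,|h-h'|^{-1})+\OO(1)$.

This paper proves that the replacement is legitimate, up to a bounded shift, with no assumption on the shape of the extremal problem. For a function $\varphi:[-1,1]\to[-\infty,\infty)$ which is bounded above, set
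$$
M_\zeta=\sup_{|h|\leq1}\big(\log|\zeta(\tfrac12+\ii\tau+\ii h)|+\varphi(h)\big),\qquad M_G=\sup_{|h|\leq1}\big(G(h)+\varphi(h)\big).
$$
Taking $\varphi=0$ on a set and $\varphi=-\infty$ elsewhere gives the maximum over that set.

\begin{theorem}\label{thm:max}
For every $\e>0$ there exists $C>0$ such that for all $T\geq C$, all $\varphi$ as above and all $v\in\mathbb R$,
$$
(1-\e)\,\PP(M_G>v+C)-(\log T)^{-\frac13}\leq \PP(M_\zeta>v)\leq(1+\e)\,\PP(M_G>v-C)+(\log T)^{-\frac13}.
$$
\end{theorem}

The function $\varphi$ may depend on $T$ and needs no regularity. For $\varphi=0$, the theory of log-correlated Gaussian fields (see \cite{DRZ}) turns Theorem \ref{thm:max} into the tightness in Conjecture \ref{conj} and the tail estimate $\asymp ye^{-2y}$ for fixed $y\geq1$, due to Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2}. We do not prove the convergence in Conjecture \ref{conj}. It is sensitive to the bounded shift, which is expected to depend on the local statistics of the zeros.

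When the shift is negligible, Theorem \ref{thm:max} gives exact asymptotics on the critical line. The case of a single point already settles a conjecture of Radziwi\l\l\ \cite{Rad}, who proved the following statement for $V\leq(\log\log T)^{3/5-\e}$.

\begin{corollary}\label{cor:rad}
If $0\leq V=\oo(\log\log T)$ as $T\to\infty$, then
$$
\PP\big(\log|\zeta(\tfrac12+\ii\tau)|>V\big)\sim\int_V^\infty e^{-x^2/\log\log T}\frac{\dd x}{\sqrt{\pi\log\log T}}.
$$
\end{corollary}

Next, Selberg's theorem holds jointly at a growing number of points. For a fixed number of points see \cite{Bou}.

\begin{corollary}\label{cor:clt}
If $K=(\log T)^{\oo(1)}$, then uniformly in $h_1,\dots,h_K\in[-1,1]$ and $v_1,\dots,v_K\in\mathbb R$,
$$
\PP\big(\log|\zeta(\tfrac12+\ii\tau+\ii h_j)|\leq v_j\text{ for all }j\big)=\PP\big(G(h_j)\leq v_j\text{ for all }j\big)+\oo(1).
$$
\end{corollary}

Finally, the whole of Conjecture \ref{conj} holds on thin Cantor sets. For an integer $N\geq2$ and $r=(\log T)^{-1/N}\leq\frac13$, let $\mathcal C$ be the set of the $K=2^N$ points $\frac12\sum_{0\leq j<N}a_jr^j$, $a_j\in\{0,1\}$. Its dimension $\alpha$ is defined by $K=(\log T)^\alpha$.

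\begin{corollary}\label{cor:cantor}
As $T\to\infty$, the random variables
$$
\sqrt\alpha\,\max_{h\in\mathcal C}\log|\zeta(\tfrac12+\ii\tau+\ii h)|-\log K+\tfrac34\log\log K
$$
are tight. If $K\to\infty$ and $\alpha\to0$, however slowly, they converge in law. The limit is $F(y)=\E\exp(-c\mathcal Ze^{-2y})$, where $c>0$ and $\mathcal Z$ is the limit of the derivative martingale of the binary Gaussian branching random walk, and $1-F(y)\sim Cye^{-2y}$.
\end{corollary}

Theorem \ref{thm:max} comes from a comparison of partition functions, valid on intervals of any length.

\begin{theorem}\label{thm:kahane}
Let $0<\lambda\leq4$ and $\e>0$. There exists $C>0$ such that for all $T\geq C$, all finite measures $\nu$ on $[-T/8,T/8]$ and all continuous, nondecreasing, concave $\Phi:[0,\infty)\to[0,\infty)$,
$$
(1-\e)\,\E\,\Phi\Big(\frac1C\int e^{\lambda G}\dd\nu\Big)\leq\E\,\Phi\Big(\int|\zeta(\tfrac12+\ii\tau+\ii h)|^\lambda\dd\nu(h)\Big)\leq(1+\e)\,\E\,\Phi\Big(C\int e^{\lambda G}\dd\nu\Big).
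$$
\end{theorem}

This is exactly what Kahane's inequality \cite{Kah} would give if $\log|\zeta|$ were a Gaussian field whose covariance is that of $G$ up to $\OO(1)$. Linear $\Phi$ corresponds to the sharp bounds on fractional moments of \cite{HRS,HS}, and $\Phi(x)=x^q$ with $\lambda=2$ to the setting of \cite{Har19}.

Earlier work on Conjecture \ref{conj} proceeded one problem at a time. The leading order is due to Najnudel \cite{Naj} under the Riemann Hypothesis, and to Arguin, Belius, Bourgade, Radziwi\l\l\ and Soundararajan \cite{ABBRS} unconditionally. Harper \cite{Har19} obtained the second order in the upper bound, and tightness was proved in \cite{ABR1,ABR2}. The recursive scheme of \cite{ABR1} was then adapted to upper bounds on mesoscopic intervals \cite{AH} and to the order of magnitude of large deviations \cite{AB,AC}. Ouimet \cite{Oui} proved a Gumbel law on growing intervals slightly to the right of the critical line. For random matrices the conjecture is now a theorem \cite{PZ,LNPZ}. The proofs in \cite{ABR1,ABR2} confine the partial sums of $\log|\zeta|$ between barriers, so they require knowing in advance how a large value is produced. No such knowledge is available for a general $\varphi$.

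Our proof uses no barrier and no ballot theorem. We replace the partition function by a nonnegative polynomial $W$ in the $p^{\pm\ii\tau}$, and we mollify $W$ itself: we construct a short polynomial $P$ for which $1-(1+W)P$ is small in the random model. Since this error is again a short polynomial, it is also small in the arithmetic setting. Thus $P$ stands for the normalization of the Gibbs measure inside the twisted fourth moment of Hughes and Young \cite{HY}. The passage from partition functions to maxima uses a second ingredient, proved by log-concavity: at low temperature, the Gibbs measure of a log-correlated Gaussian field is carried by boundedly many points, whatever the reference measure.

Several ideas come from elsewhere. Splitting the primes into blocks, with lower degrees for larger primes, goes back to \cite{Har13,RS}, and our use of \cite{HY} follows \cite{HRS,ABR1}. Turning an $L^2$ approximation into one that certifies itself is inspired by the proofs of Bazzi and Razborov that limited independence fools DNF formulas \cite{Baz,Raz}. Bounding $\zeta$ from below through analyticity and a finite Euler product is in the spirit of \cite{ABR2}. Gaussian approximation of random Euler products appears in \cite{SW}.

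Section \ref{sec:scheme} derives the theorems from three propositions. The approximate inverse is built in Section \ref{sec:inverse}, and the propositions are proved in Sections \ref{sec:zeta}, \ref{sec:gauss} and \ref{sec:freeze}. The corollaries are deduced in Section \ref{sec:cor}. Known results are stated in the appendices.\\

{\noindent\bf Notations.} Constants written $C$, and those implied by $\ll$ and $\OO$, are absolute unless stated otherwise, and may change from line to line. A constant $C_L$ may depend on the parameter $L$ of Section \ref{sec:scheme}. We write $x_+=\max(x,0)$ and $\log^\pm x=(\pm\log x)_+$.

\section{Initial Reductions}

From now on,
$$
n=\log\log T,\quad \zeta_\tau(h)=\zeta(\tfrac12+\ii\tau+\ii h),\quad \zeta^*_\tau(h)=\max_{|u|\leq e^{-n}}|\zeta_\tau(h+u)|,\quad \psi(x)=\frac{x}{1+x}.
$$
For $x,W\geq0$, with $x\leq W$ in the last inequality, we have
\begin{gather}
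\psi(x)\leq\min(x,1)\leq(1+\e)\,\psi(x/\e),\label{eq:psi1}\\
\psi(W+x)\leq\psi(W)+\min\Big(1,\frac{x}{1+W}\Big),\qquad \psi(W-x)\geq\psi(W)-\frac{x}{1+W}.\label{eq:psi2}
\end{gather}
Any $\Phi$ as in Theorem \ref{thm:kahane} is an increasing limit of mixtures of constants and of the functions $\min(x/z,1)$, $z>0$. Since $\nu$ can be multiplied by a scalar, \eqref{eq:psi1} reduces Theorem \ref{thm:kahane} to the following statement.

\begin{theorem}\label{thm:psi}
Let $0<\lambda\leq4$ and $\e>0$. There exists $C=C(\lambda,\e)$ such that for $T\geq C$ and all finite measures $\nu$ on $[-T/8,T/8]$,
\begin{align}
\E\,\psi\Big(\int(\zeta^*_\tau)^\lambda\dd\nu\Big)&\leq(1+\e)\,\E\,\psi\Big(C\int e^{\lambda G}\dd\nu\Big),\label{eq:up}\\
\E\,\psi\Big(\int|\zeta_\tau|^\lambda\dd\nu\Big)&\geq(1-\e)\,\E\,\psi\Big(\frac1C\int e^{\lambda G}\dd\nu\Big).\label{eq:low}
\end{align}
\end{theorem}

For Theorem \ref{thm:max} we discretize the suprema. We may assume $\varphi\not\equiv-\infty$. Cut $[-1,1]$ along $e^{-n}\mathbb Z$. In each piece where $\varphi\not\equiv-\infty$, pick a point at which $\varphi$ is within $1$ of its supremum over that piece. The resulting set $\mathcal H$ is \emph{sparse}, meaning that it has at most three points in any interval of length $e^{-n}$. With $c_h=e^{\varphi(h)}$,
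\begin{equation}\label{eq:disc}
\max_{h\in\mathcal H}c_h|\zeta_\tau(h)|\leq e^{M_\zeta}\leq e\max_{h\in\mathcal H}c_h\zeta^*_\tau(h),\qquad \max_{h\in\mathcal H}c_he^{G(h)}\leq e^{M_G}.
\end{equation}
Adding a constant to $\varphi$ only rescales the $c_h$, and we use this freely.

\begin{lemma}\label{le:disc}
For every $\e>0$ there exists $C=C(\e)$ such that
$$
\PP(M_G>C)\leq(1+\e)\,\E\,\psi\Big(\sum_{h\in\mathcal H}c_h^4e^{4G(h)}\Big).
$$
\end{lemma}

\begin{proof}
Let $Z$ be the sum above. Put $o_h=\int_{-1}^1e^{-n}|G'(h+ue^{-n})|\dd u$ and $\widehat Z=\sum c_h^4e^{4G(h)+4o_h}$, so that $e^{4M_G}\leq e^4\widehat Z$. Since $\sum_{p\leq T}(\log p)/p\ll e^n$, the variable $e^{-n}G'(x)$ has bounded variance and bounded covariance with every $G(h)$. Lemma \ref{le:tilt} in Appendix \ref{se:gauss} and Jensen's inequality give $\E_{\QQ_h}e^{4o_h}\ll1$, and therefore $\E[\widehat Z/(1+Z)]\ll\E\,\psi(Z)$. By \eqref{eq:psi1} and \eqref{eq:psi2},
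$$
\PP(\widehat Z>\e^{-2})\leq(1+\e)\,\E\,\psi(Z+\e\widehat Z)\leq(1+\OO(\e))\,\E\,\psi(Z).\qedhere
$$
\end{proof}

\section{Comparison Scheme}\label{sec:scheme}

\subsection{Notations}
Let $L$ be a large integer, and let $T$ be large in terms of $L$. Put $T_L=\exp(e^{n-L})$, $d_0=L$ and $d_\ell=d_{\ell-1}^{20}$. The primes $p\leq T_L$ are divided into the blocks
$$
\mathcal P_\ell=\{p:\ n-d_\ell<\log\log p\leq n-d_{\ell-1}\},\qquad 1\leq\ell\leq J.
$$
Thus $\mathcal P_1$ contains the largest primes, and $\sum_{p\in\mathcal P_\ell}1/p\leq2d_\ell$.

We work with functions of the angles $\theta=(\theta_p)_{p\leq T_L}$. The symbol $\E_\theta$ denotes the average over independent uniform angles. Under the plain symbols $\E$ and $\PP$, a function of $\theta$ is evaluated at $\theta_p=-\tau\log p$. The degree of $\exp(\ii\sum a_p\theta_p)$ in block $\ell$ is $\sum_{p\in\mathcal P_\ell}|a_p|$. A trigonometric polynomial is \emph{short} if its degree in block $\ell$ is at most $d_\ell^{21}$ for every $\ell$. Define
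$$
Y_\ell(h)=\re\sum_{p\in\mathcal P_\ell}\frac{e^{\ii\theta_p}}{p^{1/2+\ii h}},\qquad X(h)=\sum_\ell Y_\ell(h),\qquad R(h)=\sum_\ell\min\Big(|Y_\ell(h)|,\frac{Y_\ell(h)^2}{d_\ell^3}\Big).
$$

The polynomial $b(x)=1+x+x^2/2$ is positive on $\mathbb R$, where it satisfies
\begin{equation}\label{eq:b}
|(\log b)'|\leq1,\qquad |\log b(x)-x|\leq\min(2|x|,x^2),\qquad b(x)b(-x)\geq1.
\end{equation}
For $0<\lambda\leq4$, our substitute for $|\zeta_\tau(h)|^\lambda$ is
$$
\rho_\lambda(h)=\prod_\ell\rho_{\lambda,\ell}(h),\qquad\rho_{\lambda,\ell}(h)=b\big(\lambda Y_\ell(h)/D_\ell\big)^{D_\ell},\qquad D_\ell=\lceil\lambda\rceil d_\ell^3.
$$
Note that $\rho_\lambda=\rho_1^\lambda$ when $\lambda$ is an integer. By \eqref{eq:b},
\begin{equation}\label{eq:rho}
|\log\rho_{\lambda,\ell}|\leq4|Y_\ell|,\qquad|\log\rho_\lambda-\lambda X|\leq8R,\qquad|\partial_{\theta_p}\log\rho_\lambda|\leq4p^{-1/2}.
\end{equation}

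It will be useful to mix several exponents. For finite measures $\mu'\leq\mu$ on $(0,4]\times[-T/8,T/8]$, with $\mu\neq0$, we set
$$
W=\int\rho_\lambda(h)\,\dd\mu(\lambda,h),\qquad W'=\int\rho_\lambda(h)\,\dd\mu'(\lambda,h),\qquad \mm=\E_\theta\,\psi(W).
$$
All estimates are uniform in $\mu$ and $\mu'$.

\subsection{Comparison steps}
The first proposition contains all the number theory.

\begin{prop}\label{prop:zeta}
The following holds.
\begin{enumerate}[(i)]
\item Both $\E\,\psi(W)$ and $\E[\psi(W)\1(\tau\leq2T-1)]$ are equal to $(1+\OO(1/L))\mm$, and
$$
\E\Big[\frac{W'}{1+W}\Big]\ll\E_\theta\Big[\frac{W'}{1+W}\Big]+\frac{\mm}{L}.
$$
\item If $\mu=\delta_\lambda\otimes\nu$ and $L$ is large in terms of $\lambda$, then
$$
\E\,\psi\Big(e^{-5L}\int(\zeta_\tau^*)^\lambda\dd\nu\Big)\leq(1+\OO(1/L))\,\mm.
$$
\item There exist $C_L\geq1$ and a deterministic $u\in[0,1]$ with the following property. Call $(\lambda,h)$ bad if $C_L|\zeta_\tau(h+u)|^\lambda<\rho_\lambda(h)$, and let $W^{\rm bad}$ be the contribution of the bad pairs to $W$. Then $\E[W^{\rm bad}/(1+W)]\ll\mm/L$.
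\end{enumerate}
\end{prop}

The second one makes the random model Gaussian. Let $G^\circ$ be the part of \eqref{eq:G} with $L<p\leq T_L$. Let $\widetilde X=G^\circ+\re\sum_{p\leq L}e^{\ii\theta_p}p^{-1/2-\ii h}$, with uniform angles independent of $G^\circ$. Then $|\widetilde X-G^\circ|\leq L$.

\begin{prop}\label{prop:gauss}
We have
$$
\E_\theta\Big[\frac{W'}{1+W}\Big]=\E\bigg[\frac{\int e^{\lambda\widetilde X(h)}\dd\mu'}{1+\int e^{\lambda\widetilde X(h)}\dd\mu}\bigg]+\OO(L^{-1/2}\mm).
$$
\end{prop}

The third one concerns Gaussian vectors only. Write $\delta(h,h')=\log^+(e^n|h-h'|)$.

\begin{definition}\label{df:log}
A centered Gaussian vector $\Gamma$, indexed by a sparse set $\mathcal H\subset[-1,1]$, is $A$-log-correlated if there are centered variables $\Gamma_k(h)$, for integers $1\leq k\leq n+2$, jointly Gaussian with $\Gamma$, such that
$$
\Var\Gamma_k(h)\leq\tfrac k2+A,\qquad\big|\Cov(\Gamma_k(h),\Gamma(h'))-\tfrac12(k-\delta(h,h'))_+\big|\leq A.
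$$
\end{definition}

By the prime number theorem, this holds for $G$ with $A=\OO(1)$ and for $G^\circ$ with $A=\OO(L)$: take for $\Gamma_k$ the contribution of the primes with $\log\log p>n-k$.

\begin{prop}\label{prop:freeze}
For every $A$ and $\e>0$ there exists $\kappa>0$ with the following property. Let $\Gamma$ be $A$-log-correlated, let $a_h>0$ be arbitrary, and put $w_h=a_he^{3\Gamma(h)}/(1+\sum_{h'}a_{h'}e^{3\Gamma(h')})$. Then
$$
\E\sum_hw_h\1(w_h<\kappa)\leq\e\,\E\sum_hw_h+\OO_A(e^{-2n/5}).
$$
\end{prop}

Applied to the weights $\kappa a_h$, with $\e\leq\frac12$, this gives
\begin{equation}\label{eq:freeze}
\E\,\psi\Big(\kappa\sum_ha_he^{3\Gamma(h)}\Big)\leq(1+2\e)\,\PP\Big(\max_ha_he^{3\Gamma(h)}>1\Big)+\OO_A(e^{-2n/5}).
\end{equation}

\subsection{Proof of the theorems}
In both proofs we take $L\geq\e^{-2}$, and it is enough to obtain factors $1+\OO(\e)$.

\begin{proof}[Proof of Theorem \ref{thm:psi}]
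Let $\mu=\mu'=\delta_\lambda\otimes\nu$. The covariances of $G^\circ$ and $G$ differ by $\OO(L)$. Hence Proposition \ref{prop:gauss} and Lemma \ref{le:kahane} in Appendix \ref{se:gauss} give
\begin{equation}\label{eq:mG}
(1-\OO(\e))\,\E\,\psi\Big(\frac1{C_L}\int e^{\lambda G}\dd\nu\Big)\leq\mm\leq(1+\OO(\e))\,\E\,\psi\Big(C_L\int e^{\lambda G}\dd\nu\Big).
\end{equation}
After rescaling $\nu$, Proposition \ref{prop:zeta} (ii) yields \eqref{eq:up}. With the notations of part (iii), we have $C_L\int|\zeta_{\tau+u}|^\lambda\dd\nu\geq W-W^{\rm bad}$. Translating $\tau$ by $u$ and using \eqref{eq:psi2},
$$
\E\,\psi\Big(C_L\int|\zeta_\tau|^\lambda\dd\nu\Big)\geq\E\big[\psi(W)\1(\tau\leq2T-1)\big]-\E\Big[\frac{W^{\rm bad}}{1+W}\Big]\geq(1-\OO(\e))\mm.
$$
With \eqref{eq:mG}, this proves \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
For the upper bound, let $\kappa$ be given by Proposition \ref{prop:freeze} for $G$, and let $C$ be large in terms of $\e$. By \eqref{eq:disc}, \eqref{eq:psi1}, \eqref{eq:up} with $\lambda=3$, and \eqref{eq:freeze},
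\begin{align*}
\PP(M_\zeta>C)&\leq(1+\e)\,\E\,\psi\Big(\e^{-1}e^{3-3C}\sum_hc_h^3\zeta^*_\tau(h)^3\Big)\leq(1+\OO(\e))\,\E\,\psi\Big(\kappa\sum_hc_h^3e^{3G(h)}\Big)\\
&\leq(1+\OO(\e))\,\PP(M_G>0)+\OO(e^{-2n/5}).
\end{align*}
Adding a constant to $\varphi$ gives the claim.

For the lower bound we must rule out that $W$ is large because of many small terms. This is detected by a second exponent. Let $\e'=e^{-13L}$, let $\kappa\leq1$ be given by Proposition \ref{prop:freeze} for $G^\circ$ and $\e'$, and put $\eta=\e'\kappa$. Take
$$
\mu'=\eta\sum_{h\in\mathcal H}c_h^3\delta_{(3,h)},\qquad\mu=\mu'+\sum_{h\in\mathcal H}c_h^4\delta_{(4,h)}.
$$
With $x_h=c_h\rho_1(h)$, we have $W'=\eta\sum x_h^3$ and $W=W'+\sum x_h^4$.

We first show that $W'$ is negligible. Define $Z'$ and $Z$ as $W'$ and $W$, with $y_h=c_he^{G^\circ(h)}$ in place of $x_h$, and let $w_h=\eta y_h^3/(1+Z')$. If $w_h\geq\kappa$ for some $h$, then $y_h^3\geq(1+Z')/\e'\geq1$, so $Z\geq y_h^4\geq(1+Z')/\e'$. Therefore in all cases
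$$
\frac{Z'}{1+Z}\leq\e'\psi(Z')+\sum_hw_h\1(w_h<\kappa).
$$
By Proposition \ref{prop:freeze}, the right-hand side has mean at most $2\e'\E\,\psi(Z')+C_Le^{-2n/5}$. Since $|\widetilde X-G^\circ|\leq L$, Proposition \ref{prop:gauss} gives $\E\,\psi(Z')\ll e^{4L}\mm$ and
$$
\E_\theta\Big[\frac{W'}{1+W}\Big]\leq e^{8L}\,\E\Big[\frac{Z'}{1+Z}\Big]+\OO(\e\mm)\ll\e\mm+C_Le^{-2n/5}.
$$
By Proposition \ref{prop:zeta} (i), the same bound holds for $\E[W'/(1+W)]$.

Let $\mathcal G$ be the event that, for some $h$, we have $x_h>\eta$ and $(4,h)$ is not bad. On $\mathcal G$ we have $\max_hc_h|\zeta_{\tau+u}(h)|>\eta/C_L$. Outside $\mathcal G$ we have $\sum x_h^4\leq W'+W^{\rm bad}$, so that
$$
\1(\mathcal G)\geq\psi(W)-\frac{2W'+W^{\rm bad}}{1+W}.
$$
Translating $\tau$ by $u$ and using Proposition \ref{prop:zeta}, we obtain
$$
\PP\big(M_\zeta>\log(\eta/C_L)\big)\geq\PP(\mathcal G,\ \tau\leq2T-1)\geq(1-\OO(\e))\mm-C_Le^{-2n/5}.
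$$
Finally $\mm\geq\E_\theta\psi(\sum x_h^4)\geq(1-\OO(\e))\PP(M_G>C_L)$, by \eqref{eq:mG} and Lemma \ref{le:disc}. Adding a constant to $\varphi$ concludes the proof.
\end{proof}

\section{Approximate Inverse}\label{sec:inverse}

\subsection{The tilted measure}
Consider the probability measure
$$
\QQ(\dd\theta,\dd\lambda,\dd h)=\frac1{\mm}\,\frac{\rho_\lambda(h)}{1+W}\,\dd\theta\,\dd\mu(\lambda,h),
$$
where $\dd\theta$ is the uniform law. A function $\Xi(\theta,\lambda,h)\geq0$ is \emph{moderate} if $\E_\QQ\,\Xi^s\leq\exp(Cs^3)$ for all $s\geq1$. Sums and products of boundedly many moderate functions are moderate.

For complex $z$ with $|z|\leq1/\log T_L$, let $\mathcal E(h,z)=\prod_{p\leq T_L}(1-e^{\ii\theta_p}p^{-1/2-\ii h-z})^{-1}$. Then
\begin{equation}\label{eq:euler}
\log|\mathcal E(h,z)|=X(h)+X^*(h,z)+\OO(1),
\end{equation}
where
$$
X^*(h,z)=\re\sum_{p\leq T_L}\Big(\frac{e^{\ii\theta_p}(p^{-z}-1)}{p^{1/2+\ii h}}+\frac{e^{2\ii\theta_p}}{2p^{1+2\ii h+2z}}\Big).
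$$
We also use the short polynomial $H(h,z)=1+X^*(h,z)^2+\sum_\ell Y_\ell(h)^2/d_\ell^3$, which dominates $|X^*|+R$.

\begin{lemma}\label{le:moderate}
Uniformly in $u\in\mathbb R$ and $|z|\leq1/\log T_L$, the functions
$$
e^{R(h+u)},\qquad e^{|X^*(h+u,z)|},\qquad H(h+u,z),\qquad T^{-1/10}e^{-4X(h+u)}
$$
are moderate. Moreover $\E_\QQ\,e^{8R(h)}=1+\OO(L^{-1/2})$.
\end{lemma}

\begin{proof}
Condition on $(\lambda,h)$. By \eqref{eq:rho}, the logarithm of the density of $\theta$ has $\theta_p$-derivative at most $8p^{-1/2}$ in absolute value. So, given any set of the other angles, $\theta_p$ has density $1+\OO(p^{-1/2})$. Let $u_p(\theta_p)$ be real, with uniform mean zero and $|u_p|\leq\gamma_p$. Revealing the angles one by one and using Hoeffding's lemma,
$$
\E_\QQ\exp\Big(\sum_pu_p\Big)\leq\exp\Big(C\sum_p(\gamma_pp^{-1/2}+\gamma_p^2)\Big).
$$
This also holds conditionally on any angles absent from the sum. In particular
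\begin{equation}\label{eq:laplace}
\E_\QQ\,e^{sV}\leq\exp\big(Cd(|s|+s^2)\big),\qquad s\in\mathbb R,
\end{equation}
for $(V,d)=(Y_\ell,d_\ell)$, $(X,n)$ and $(X^*,1)$. In the last case we use $\gamma_p\ll p^{-1/2}\log p/\log T_L+1/p$.

This settles the second function. It settles the third because $\|Y_\ell\|_{L^{2s}(\QQ)}\ll d_\ell\sqrt s$, and the fourth because $Cns^2-se^n/10\leq C's^3$.

For $R$ we treat the blocks successively. A block with $d=d_\ell<s$ contributes a factor at most $\E_\QQ e^{s|Y_\ell|}\leq\exp(Cds^2)$. For $d\geq s$, write $\exp(sY_\ell^2/d^3)$ as the mean of $\exp(\sqrt{2s/d^3}\,\mathcal NY_\ell)$ over a standard Gaussian $\mathcal N$. Then \eqref{eq:laplace} bounds the factor by
$$
\E\exp\big(C\sqrt{s/d}\,|\mathcal N|+Cs\mathcal N^2/d^2\big)\leq\exp\big(C\sqrt{s/d}\big).
$$
The product over all blocks is at most $\exp(Cs^3)$, and at most $\exp(CL^{-1/2})$ when $s=8$.
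\end{proof}

\subsection{Construction}
The next lemma is the core of the paper.

\begin{lemma}\label{le:inverse}
There is a real trigonometric polynomial $P$, of degree at most $d_\ell^{20}$ in block $\ell$, such that $\ee=1-(1+W)P$ satisfies
$$
\E_\theta[\ee^2]\leq\mm/L,\qquad\text{and}\qquad\E_\QQ[\ee^2\,\Xi]\ll1\ \text{ for moderate }\Xi.
$$
\end{lemma}

Let $f=1/(1+W)$ and $\Delta_\ell=\sum_{p\in\mathcal P_\ell}\partial_{\theta_p}^2$. Let $\Pi_\ell$ be the projection on the frequencies with $\sum_{p\in\mathcal P_\ell}a_p^2\leq d_\ell^{20}$. With $t_\ell=d_\ell^{-6}$, we define
$$
S_\ell=1-(1-e^{t_\ell\Delta_\ell})^{d_\ell},\qquad A_\ell=\Pi_\ell S_\ell,\qquad P=A_1\cdots A_Jf.
$$
Then $P$ is real and has the required degrees. Telescoping gives $\ee=\sum_\ell(\ee'_\ell+\ee''_\ell)$, where
$$
\ee_\ell'=(1+W)A_1\cdots A_{\ell-1}(1-S_\ell)f,\qquad\ee_\ell''=(1+W)A_1\cdots A_{\ell-1}(1-\Pi_\ell)S_\ell f.
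$$

Fix $\ell$, write $d=d_\ell$, $t=t_\ell$, and freeze the angles of the blocks $j>\ell$, that is, of the smaller primes. Below, $\|\cdot\|_q$ is the $L^q$ norm for the uniform law of the remaining angles. The quantity
$$
\overline W=\int\prod_{j>\ell}\rho_{\lambda,j}(h)\,\dd\mu
$$
is now a constant. Put $\rho_{\leq}=\prod_{j\leq\ell}\rho_{\lambda,j}(h)$ and $U=(1+W)/(1+\overline W)$. By \eqref{eq:rho} and Hoeffding's lemma, $\|\rho_\leq^{\pm1}\|_q\leq e^{Cqd}$ for $q\geq1$. We have $W/\overline W=\int\rho_\leq\dd\overline\mu$ for a frozen probability measure $\overline\mu$, and $U$ is an average of $1$ and $W/\overline W$. By convexity,
\begin{equation}\label{eq:U}
\|(W/\overline W)^{\pm1}\|_q\leq e^{Cqd},\qquad\|U^{\pm1}\|_q\leq e^{Cqd}.
\end{equation}

\begin{lemma}\label{le:derivative}
We have $\|\Delta_\ell^d\,U^{-1}\|_8\leq(Cd^5)^d\,\psi(\overline W)$.
\end{lemma}

\begin{proof}
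Let $(g_p)_{p\in\mathcal P_\ell}$ be independent standard real Gaussians and $\partial=\sum g_p\partial_{\theta_p}$. The mean of $\partial^{2d}$ over $g$ is $(2d-1)!!\,\Delta_\ell^d$. So it suffices to bound $\|\partial^{2d}U^{-1}\|_8$, where the norms now include the average over $g$. Set
$$
\Lambda(h)=\max\Big(1,\max_{1\leq j\leq2d}|\partial^jY_\ell(h)|^{1/j}\Big).
$$
The Taylor polynomial of degree $2d$ of $v\mapsto Y_\ell(h;\theta+vg)$ moves by at most $1$ in the complex disc $|v|\leq1/(2\Lambda)$. Also $|(\log b)'|\leq4$ within distance $\frac12$ of the real axis. Cauchy's estimate therefore gives $|\partial^j\rho_\lambda|\leq j!(C\Lambda)^j\rho_\lambda$ for $1\leq j\leq2d$. The measure $f\rho_\lambda\dd\mu$ has mass at most $1$, so by H\"older's inequality
$$
f\,|\partial^jW|\leq j!\,(C\Lambda_*)^j,\qquad\text{where }\Lambda_*^{2d}=f\int\rho_\lambda\Lambda^{2d}\dd\mu.
$$
Hence the Taylor polynomial of $1+W$ keeps at least half of its modulus on a disc of radius $\gg1/\Lambda_*$. A second use of Cauchy's estimate gives $|\partial^{2d}f|\leq(2d)!(C\Lambda_*)^{2d}f$. As $U^{-1}=(1+\overline W)f$, this means
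\begin{equation}\label{eq:pointwise}
|\partial^{2d}U^{-1}|\leq(Cd^2)^d\,\psi(\overline W)\,U^{-2}\int\rho_\leq\Lambda^{2d}\dd\overline\mu.
\end{equation}

Given $g$, the variable $\partial^jY_\ell(h)$ is a sum of independent centered terms bounded by $|g_p|^jp^{-1/2}$. For $q=48d/j$, it follows that
$$
\|\partial^jY_\ell(h)\|_q\ll\sqrt q\,\Big\|\sum_{p\in\mathcal P_\ell}\frac{g_p^{2j}}p\Big\|_{q/2}^{1/2}\ll d\,(48d)^{j/2}.
$$
Raising to the power $2d/j$ and summing over $j$ gives $\|\Lambda^{2d}\|_{24}\leq(Cd^3)^d$. The lemma follows from \eqref{eq:pointwise} and \eqref{eq:U}, by the inequalities of Minkowski and H\"older.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:inverse}]
We use the hypercontractivity of the heat semigroup on the circle \cite{Wei}, which tensorizes: on any torus, $\|e^{s\Delta}F\|_{L^q}\leq\|F\|_{L^2}$ when $e^{2s}\geq q-1$. The multiplier of $S_j$ lies in $[0,1]$. Taking $s=1$, we see that $A_j$ has norm at most $\exp(d_j^{20})=\exp(d_{j+1})$ on $L^q$, for $2\leq q\leq8$. So $A_1\cdots A_{\ell-1}$ has norm at most $e^{2d}$ on these spaces.

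Since $1-e^{t\Delta_\ell}=-\int_0^te^{s\Delta_\ell}\Delta_\ell\,\dd s$, we have $\|(1-S_\ell)U^{-1}\|_8\leq t^d\|\Delta_\ell^dU^{-1}\|_8$. Lemma \ref{le:derivative} and \eqref{eq:U} give
\begin{equation}\label{eq:e1}
\|\ee_\ell'\|_4\leq\|U\|_8\,e^{2d}\,t^d(Cd^5)^d\psi(\overline W)\leq(C/d)^d\,\psi(\overline W).
\end{equation}

The operator $(1-\Pi_\ell)S_\ell$ kills constants, and $F=U^{-1}-1=\psi(\overline W)U^{-1}(1-W/\overline W)$ satisfies $\|F\|_3\leq e^{Cd}\psi(\overline W)$. The multiplier of $S_\ell$ is at most $d\exp(-t\sum a_p^2)$. Hypercontractivity in block $\ell$, with $s=t/2$, then gives
$$
\|(1-\Pi_\ell)S_\ell F\|_{2+t}\leq d\,e^{-d^{14}/2}\|F\|_{2+t}.
$$
By H\"older's inequality and $\|U\|_{15/t}\leq\exp(Cd^7)$, we obtain
\begin{equation}\label{eq:e2}
\|\ee_\ell''\|_{2+t/2}\leq e^{-d^{14}/3}\,\psi(\overline W).
\end{equation}

We now average over the frozen angles. We have $\psi(W)\geq\psi(\overline W)\min(1,W/\overline W)$, and by \eqref{eq:U} and Jensen's inequality the minimum has conditional mean at least $e^{-Cd}$. Thus $\E_\theta\,\psi(\overline W)^q\leq e^{Cd}\mm$ for all $q\geq1$. Summing \eqref{eq:e1} and \eqref{eq:e2},
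$$
(\E_\theta\,\ee^2)^{1/2}\leq\mm^{1/2}\sum_\ell(C/d_\ell)^{d_\ell},
$$
which gives the first claim.

For the second claim, note that $\E_\QQ|F|^q\leq\mm^{-1}\E_\theta|F|^q$ for any function $F$ of $\theta$. Apply H\"older's inequality, with $\Xi\in L^2(\QQ)$ against $\ee_\ell'$ and with $\Xi\in L^{1+4/t}(\QQ)$ against $\ee''_\ell$. We find
$$
\E_\QQ[(\ee_\ell')^2\Xi]\leq(C/d)^{2d},\qquad\E_\QQ[(\ee_\ell'')^2\Xi]\leq\exp\big(-\tfrac23d^{14}+Cd^{12}\big).
$$
The square roots of these bounds are summable over $\ell$.
\end{proof}

\section{Comparison with the Zeta Function}\label{sec:zeta}

This section proves Proposition \ref{prop:zeta}. We keep $f$, $P$ and $\ee$ from Section \ref{sec:inverse}. The nonnegative polynomial $\omega=(1+W)P^2=f(1-\ee)^2$ will play the role of $f$. Indeed, distinguishing whether $|\ee|\leq\frac12$, we have
\begin{equation}\label{eq:key}
\min(1,fx)\leq4\omega x+4\ee^2,\qquad x\geq0.
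\end{equation}

\subsection{Proof of (i)}
The polynomial $\ee^2$ is short, so $\E[\ee^2]\leq2\mm/L$ by Lemma \ref{le:mean} in Appendix \ref{se:moments}. The polynomial
$$
F=1-P(1+\ee)=\psi(W)+f\ee^2
$$
is also short, and $\psi(W)\leq F\leq\psi(W)+\ee^2$. By Lemma \ref{le:mean} again, $\E\,\psi(W)=(1+\OO(1/L))\mm$. The event $\tau>2T-1$ contributes at most $T^{-1}\sup F\leq T^{-1/2}\mm$. Finally, \eqref{eq:key} bounds $fW'$ by the short polynomial $4\omega W'+4\ee^2$, which is at most $8fW'+12\ee^2$. This gives the last claim.

\subsection{Mollified fourth moment}
Fix $0<\lambda_0\leq4$. With the $D_\ell$ attached to $\lambda_0$, write $4D_\ell/\lambda_0=m_\ell+\beta_\ell$, where $m_\ell$ is an integer and $0\leq\beta_\ell<1$. Put $b_\ell=b(-\lambda_0Y_\ell(h)/D_\ell)$ and
$$
\sigma(h)=\prod_\ell\big((1-\beta_\ell)b_\ell^{m_\ell}+\beta_\ell b_\ell^{m_\ell+1}\big).
$$
By \eqref{eq:b} and the inequality of arithmetic and geometric means,
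\begin{equation}\label{eq:sigma}
\sigma\geq\rho_{\lambda_0}^{-4/\lambda_0},\qquad|\log\sigma+4X|\leq9R+1.
\end{equation}
Define a finite measure $\MM$ on the triples $(\tau,\lambda,h)$ by
$$
\MM[\Xi]=\frac1{\mm}\,\E\Big[\omega\int\rho_\lambda(h)\,\Xi\,\dd\mu\Big].
$$

\begin{lemma}\label{le:M}
For $L$ large in terms of $\lambda_0$, uniformly in $|u|\leq T/8$ and $|z|\leq1/\log T_L$,
$$
\MM[H(h+u,z)]\ll1,\qquad\MM\big[\sigma(h+u)\,\zeta^*_\tau(h+u)^4\big]\ll e^{4L}.
$$
\end{lemma}

\begin{proof}
For moderate $\Xi$, Lemma \ref{le:inverse} gives
\begin{equation}\label{eq:model}
\frac1\mm\,\E_\theta\Big[\omega\int\rho_\lambda(h)\,\Xi\,\dd\mu\Big]=\E_\QQ[(1-\ee)^2\Xi]\ll1.
\end{equation}
The first claim follows from Lemma \ref{le:mean}. For the second, apply Lemma \ref{le:fourth} in Appendix \ref{se:moments} at the point $h+u$ to the short polynomial $\omega\rho_\lambda(h)\sigma(h+u)$, and integrate against $\mu$. We obtain $\OO(e^{4L})$ times an average over $z$ of the left-hand side of \eqref{eq:model}, with
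$$
\Xi=\sigma(h+u)\big(|\mathcal E(h+u,z)|^4+T^{-1/10}\big).
$$
This function is moderate by \eqref{eq:euler}, \eqref{eq:sigma} and Lemma \ref{le:moderate}.
\end{proof}

\subsection{Proof of (ii)}
Take $\lambda_0=\lambda$. From $x\leq1+x^{4/\lambda}$ and \eqref{eq:sigma} we get $(\zeta_\tau^*)^\lambda\leq\rho_\lambda(1+\sigma(\zeta_\tau^*)^4)$. By \eqref{eq:psi2} and \eqref{eq:key},
$$
\E\,\psi\Big(e^{-5L}\int(\zeta^*_\tau)^\lambda\dd\nu\Big)\leq\E\,\psi(W)+4e^{-5L}\mm\,\MM[\sigma(\zeta_\tau^*)^4]+4\E[\ee^2].
$$
Part (i) and Lemma \ref{le:M} complete the proof.

\subsection{Proof of (iii)}
The lower bound on $\zeta$ follows from upper bounds, by analyticity. Given $\tau$ and $|h|\leq T/8$, put
$$
\mathcal F(z)=\zeta(s)\prod_{p\leq T_L}(1-p^{-s}),\qquad s=\tfrac12+\ii\tau+\ii h+\frac z{\log T_L},\qquad I=\int_{\mathbb R}\frac{\log^+|\mathcal F(\ii v)|}{(1+|v|)^{3/2}}\dd v.
$$

\begin{lemma}\label{le:poisson}
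We have $\int_0^1\log^-|\mathcal F(\ii v)|\dd v\ll(1+I)^4$.
\end{lemma}

\begin{proof}
The factor $B=(s-1)/s$ has modulus $1$ for $\re z=0$, and modulus at least $\frac12$ for real $z>0$. The Dirichlet series of $\mathcal F-1$ is supported on integers larger than $T_L$. So $B\mathcal F$ and $B(\mathcal F-1)e^z$ are holomorphic, with polynomial growth, in $\re z\geq0$. The logarithm of the modulus of each is then at most the Poisson integral of its boundary values.

For $x\geq1$, the kernel $\mathcal K_x(v)=x/(\pi(x^2+v^2))$ is $\ll x^{1/2}(1+|v|)^{-3/2}$. Hence
$$
|\mathcal F(x)-1|\leq4\exp(-x+Cx^{1/2}I),
$$
and we may choose $x\ll(1+I)^2$ with $|\mathcal F(x)|\geq\frac12$. The Poisson inequality for $B\mathcal F$ gives
$$
\int\log^-|\mathcal F(\ii v)|\,\mathcal K_x(v)\dd v\leq\log4+Cx^{1/2}I.
$$
Since $\mathcal K_x\gg1/x$ on $[0,1]$, the lemma follows.
\end{proof}

Take $\lambda_0=4$ and write $u=v/\log T_L$. By \eqref{eq:euler} and \eqref{eq:sigma},
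$$
4\log^+|\mathcal F(\ii v)|\leq\sigma(h+u)|\zeta_\tau(h+u)|^4+CH(h+u,0).
$$
So $\MM[\log^+|\mathcal F(\ii v)|]\ll e^{4L}$ for $|v|\leq T$, by Lemma \ref{le:M}. For $|v|>T$ we have trivially $\log^+|\mathcal F(\ii v)|\ll\log|v|+T_L^{1/2}\ll|v|^{1/4}$. As $\MM[1]\ll1$, we conclude that $\MM[I]\ll e^{4L}$.

For $0\leq v\leq1$, Equations \eqref{eq:rho} and \eqref{eq:euler} give
$$
\log\rho_\lambda(h)-\lambda\log|\zeta_\tau(h+u)|\leq4\log^-|\mathcal F(\ii v)|+CH(h,\ii u).
$$
We apply Markov's inequality three times: to $I$, to $\log^-|\mathcal F|$ through Lemma \ref{le:poisson}, and to $H$. It shows that the right-hand side is at most a constant $\log C_L$, outside a set of $\MM\otimes\dd v$-measure $\OO(1/L)$. Hence, for some $v\in[0,1]$, the bad pairs satisfy $\E[\omega W^{\rm bad}]\ll\mm/L$. Since $fW^{\rm bad}\leq1$, part (iii) follows from \eqref{eq:key}.

\section{Gaussian Approximation}\label{sec:gauss}

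We now prove Proposition \ref{prop:gauss}, assuming $\mu'\neq0$. Define $\widehat W$ and $\widehat W'$ as $W$ and $W'$, with $e^{\lambda X}$ in place of $\rho_\lambda$. Then
$$
\Big|\frac{W'}{1+W}-\frac{\widehat W'}{1+\widehat W}\Big|\leq\frac{|W'-\widehat W'|+|W-\widehat W|}{1+W}.
$$
By \eqref{eq:rho} and Lemma \ref{le:moderate}, the $\E_\theta$-mean of this is at most $2\mm\,\E_\QQ[e^{8R}-1]\ll L^{-1/2}\mm$.

Next we use Lindeberg's method to replace $e^{\ii\theta_p}$ by $\xi_p$, for one prime $p>L$ at a time. Given all the other coefficients, our ratio is a function of the coefficient $z$ of $p$ of the form
$$
\phi(z)=\frac{\int\exp(\lambda\re(zp^{-1/2-\ii h}))\,\dd\nu'}{1+\int\exp(\lambda\re(zp^{-1/2-\ii h}))\,\dd\nu},
$$
for some finite measures $\nu',\nu$. Up to a constant, $\log\phi$ is the difference of the cumulant generating functions of two random vectors bounded by $4p^{-1/2}$. Its derivatives of order $j\in\{1,2,3\}$ are therefore $\OO(p^{-j/2})$, and the third derivatives of $\phi$ are $\OO(p^{-3/2}e^{8|z|}\phi(0))$. The variables $e^{\ii\theta_p}$ and $\xi_p$ have the same moments of order one and two, and $\phi(0)\ll\phi(e^{\ii\theta_p})$. By Taylor's formula,
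$$
\E\,\phi(\xi_p)=(1+\OO(p^{-3/2}))\,\E_\theta\,\phi(e^{\ii\theta_p}).
$$
The product of these factors over $p>L$ is $1+\OO(L^{-1/2})$, which proves the proposition.

\section{Freezing}\label{sec:freeze}

This section proves Proposition \ref{prop:freeze}. Implied constants depend on $A$, and we may assume that $n$ is large in terms of $A$. As in Lemma \ref{le:tilt}, let $\pi_h=\E\,w_h$ and $\QQ_h=w_h\PP/\pi_h$. Put $\pi=\sum_h\pi_h$ and
$$
B_h(k)=\sum_{h':\,\delta(h,h')<k}w_{h'},\qquad q_h(k)=1-\E_{\QQ_h}B_h(k).
$$
The sum defining $B_h(k)$ has $\OO(e^k)$ terms, and $q_h$ is nonincreasing.

The idea is as follows. If $q_h(k)$ is close to $1$, the last $k$ increments at $h$ must be very steep under $\QQ_h$. Such increments are too rare to occur near another sample of the Gibbs measure. So $q_h$ can hardly increase any further, as $k$ decreases, once it has passed $0.9$.

\subsection{Steep increments}
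By Lemma \ref{le:tilt} and Definition \ref{df:log},
$$
\E_{\QQ_h}\Gamma_k(h)\geq\tfrac32k\,q_h(k)-6A,\qquad\text{and}\qquad\E_{\QQ_{h'}}\Gamma_k(h)\leq6A\ \text{ if }\delta(h,h')\geq k.
$$
The concentration part of Lemma \ref{le:tilt} then yields
\begin{align}
\QQ_h(\Gamma_k(h)\leq1.2k)&\ll e^{-k/50}&&\text{if }q_h(k)\geq0.9,\label{eq:steep1}\\
\QQ_{h'}(\Gamma_k(h)>1.2k)&\ll e^{-1.4k}&&\text{if }\delta(h,h')\geq k.\label{eq:steep2}
\end{align}
Now $\pi_h(q_h(k)-q_h(k+1))$ is the sum of $\E[w_hw_{h'}]$ over the $h'$ with $k\leq\delta(h,h')<k+1$. On the event $\Gamma_k(h)\leq1.2k$ we use $\sum_{h'}w_{h'}\leq1$ and \eqref{eq:steep1}. On its complement we use $w_h\leq1$ and \eqref{eq:steep2}, noting that each $h'$ is paired with $\OO(e^k)$ points $h$. This gives
\begin{equation}\label{eq:loss}
\sum_h\pi_h\big(q_h(k)-q_h(k+1)\big)\1(q_h(k)\geq0.9)\ll\pi\,e^{-k/50}.
\end{equation}

\subsection{An atom with positive probability}
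Let $k_1=\lceil n\rceil+1$, and let $k_0$ be an integer, large in terms of $\e$ and $A$. We discard three sets of points.

First, we discard the $h$ with $q_h(k_1)\geq0.9$. By \eqref{eq:steep1}, each of them has $\pi_h\leq2\,\PP(\Gamma_{k_1}(h)>1.2k_1)\ll e^{-1.4n}$. Their total weight is $\OO(e^{-2n/5})$. For every other $h$, monotonicity and the fact that $q_h$ is constant beyond $k_1$ give
$$
q_h(k_0)\leq0.9+\sum_{k_0\leq k<k_1}\big(q_h(k)-q_h(k+1)\big)\1(q_h(k)\geq0.9).
$$

Second, we discard the remaining $h$ with $q_h(k_0)>0.95$. By \eqref{eq:loss}, their weight is $\OO(\pi e^{-k_0/50})$.

Third, we discard the $h$ with $\QQ_h(w_h<e^{-2k_0}B_h(k_0))>0.01$. Their weight is at most
$$
100\,e^{-2k_0}\,\E\sum_hB_h(k_0)\ll\pi e^{-k_0}.
$$

We fix $k_0$ so that the last two weights add up to at most $\e\pi/2$. A point $h$ which has been kept satisfies $\E_{\QQ_h}B_h(k_0)\geq0.05$, hence $\QQ_h(B_h(k_0)\geq0.02)\geq0.03$, and so
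$$
\QQ_h(-\log w_h\leq2k_0+4)\geq0.02.
$$

\subsection{Conclusion}
For such a point, the last part of Lemma \ref{le:tilt} gives
$$
\QQ_h\big(-\log w_h>j(2k_0+5)\big)\leq0.99^j\qquad\text{for all }j\geq1.
$$
Choose $j$ with $0.99^j\leq\e/2$ and put $\kappa=e^{-j(2k_0+5)}$. Then
$$
\E\sum_hw_h\1(w_h<\kappa)=\sum_h\pi_h\QQ_h(w_h<\kappa)\leq\e\pi+\OO(e^{-2n/5}),
$$
as required.

\section{Limit Theorems}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:rad}]
Apply Theorem \ref{thm:max} to the set $\{0\}$. The variable $G(0)$ is centered Gaussian with variance $n/2+\OO(1)$. For fixed $C$ and $0\leq V=\oo(n)$, both $\PP(G(0)>V\pm C)$ are asymptotic to the integral in the statement. This integral is $e^{-\oo(n)}$, so the additive error is negligible. Finally let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:clt}]
We may assume the $h_j$ distinct. Take $\varphi(h_j)=-v_j$ and $\varphi=-\infty$ elsewhere. Nazarov's inequality \cite[Lemma A.1]{CCK} states that the maximum of $K$ jointly Gaussian variables of variance $1$, with arbitrary means, falls in an interval of length $a$ with probability $\OO(a\sqrt{\log2K})$. Thus $\PP(|M_G|\leq C)\ll C\sqrt{(\log2K)/n}=\oo(1)$, and we conclude by Theorem \ref{thm:max} with $v=0$.
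\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cantor}]
The set $\mathcal C$ is sparse. Two of its points whose digits first differ at the index $j$ are at distance $\asymp r^j$, so $\delta(h,h')=n-jn/N+\OO(1)$. Consider Brownian particles with variance $\frac12$ per unit time, which split in two at the times $jn/N$, $0\leq j<N$. Let $\Gamma(h)$, $h\in\mathcal C$, be their positions at time $n$.

The covariance of $\Gamma$ is within $\OO(1)$ of that of $G$. Taking for $\Gamma_k$ the increments after time $(n-k)_+$ shows that $\Gamma$ is $\OO(1)$-log-correlated. We can therefore compare $\max_{\mathcal C}G$ and $\max_{\mathcal C}\Gamma$ in both directions, using successively \eqref{eq:psi1}, Lemma \ref{le:kahane} and \eqref{eq:freeze}. With Theorem \ref{thm:max}, we find for every $\e$ a constant $C=C(\e)$ such that, for $T\geq C$ and all $v$,
$$
\PP\big(\max_{\mathcal C}\Gamma>v+C\big)-\e\leq\PP\big(\max_{\mathcal C}\log|\zeta_\tau|>v\big)\leq\PP\big(\max_{\mathcal C}\Gamma>v-C\big)+\e.
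$$

Now $\sqrt\alpha\,\Gamma$ is the $N$-th generation of the binary branching random walk with centered Gaussian steps of variance $\frac12\log2$. By A\"id\'ekon's theorem \cite{Aid}, its maximum minus $N\log2-\frac34\log N$ converges in law. The limit has a continuous distribution function of the stated form, and its right tail is asymptotic to a multiple of $ye^{-2y}$ \cite{Aid,BDZ}. This centering differs from $\log K-\frac34\log\log K$ by a constant. After multiplication by $\sqrt\alpha$, the shift $C$ stays bounded, and it tends to $0$ if $\alpha\to0$. Both claims follow.
\end{proof}

\appendix

\section{Mean Values of Short Polynomials}\label{se:moments}

At $\theta_p=-t\log p$, a monomial of a short polynomial becomes $(a/b)^{-\ii t}$, with $a,b$ coprime and
$$
\log(ab)\leq e^n\sum_\ell d_{\ell-1}^{420}e^{-d_{\ell-1}}\leq\tfrac1{100}\log T.
$$
So a short polynomial $F$ has at most $T^{1/50}$ coefficients, each bounded by $\E_\theta|F|$. Since $\E[(a/b)^{-\ii\tau}]\ll ab/T$ for $a\neq b$, we obtain the following.

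\begin{lemma}\label{le:mean}
If $F$ is short, then $|\E F-\E_\theta F|\leq T^{-1/2}\,\E_\theta|F|$ and $\sup|F|\leq T^{1/50}\,\E_\theta|F|$.
\end{lemma}

Let $\varpi$ be the average of the uniform laws on the four circles $|z|=3^j/\log T$, $1\leq j\leq4$.

\begin{lemma}\label{le:fourth}
If $F\geq0$ is short and $|h|\leq T/4$, then
$$
\E\big[\zeta_\tau^*(h)^4F\big]\ll e^{4L}\int\E_\theta\big[|\mathcal E(h,z)|^4F\big]\dd\varpi(z)+T^{-1/10}\,\E_\theta F.
$$
\end{lemma}

\begin{proof}
Fix a smooth $w\geq0$, supported in $[\frac12,4]$ and equal to $1$ on $[\frac34,\frac94]$. For $\mathbf z=(z_1,z_2,z_3,z_4)$, put
$$
\zeta_{\mathbf z}(t)=\zeta(\tfrac12+z_1+\ii t)\zeta(\tfrac12+z_2+\ii t)\zeta(\tfrac12+z_3-\ii t)\zeta(\tfrac12+z_4-\ii t),
$$
and $\mathcal I(\mathbf z)=T^{-1}\int\zeta_{\mathbf z}(t)F(t-h)w(t/T)\dd t$, where $F(t)$ is the value of $F$ at $\theta_p=-t\log p$. By subharmonicity, the expectation in the lemma is $\ll\max\mathcal I(z,z,\bar z,\bar z)$, over $|z|\leq2/\log T$. By Cauchy's formula, this is $\ll$ the mean of $|\mathcal I|$ on the torus $|z_j|=3^j/\log T$.

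We recall \cite[Theorem 1.1]{HY}. Write $\sigma_{x,y}(m)=\sum_{m_1m_2=m}m_1^{-x}m_2^{-y}$ and
$$
\mathcal A_p(k,l)=\sum_{j\geq0}\frac{\sigma_{z_1,z_2}(p^{j+l})\sigma_{z_3,z_4}(p^{j+k})}{p^{j+(k+l)/2}},\qquad\mathcal A(\mathbf z)=\frac{\prod_{i\leq2<j}\zeta(1+z_i+z_j)}{\zeta(2+z_1+z_2+z_3+z_4)}.
$$
Put $\mathcal Z_{a,b}(\mathbf z)=\mathcal A(\mathbf z)\prod_{p\mid ab}\mathcal A_p(v_p(a),v_p(b))/\mathcal A_p(0,0)$. For coprime $a,b$ with $ab\leq T^{2/11-\e}$, and $z_j\ll1/\log T$, the theorem states that
$$
\int\Big(\frac ab\Big)^{-\ii t}\zeta_{\mathbf z}(t)\,w\Big(\frac tT\Big)\dd t=\sum_{\mathbf z'}\mathcal Z_{a,b}(\mathbf z')\int\Big(\frac t{2\pi}\Big)^{\frac12\sum(z_j'-z_j)}w\Big(\frac tT\Big)\dd t+\OO_\e\big(T^{\frac34+\e}(ab)^{\frac78}\big).
$$
Here $\mathbf z'$ runs over six quadruples: $\mathbf z$, $(-z_3,-z_4,-z_1,-z_2)$, and the four obtained by replacing a pair $(z_i,z_j)$, $i\leq2<j$, by $(-z_j,-z_i)$.

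Summed over the monomials of $F$, the error terms contribute $\OO(T^{-1/10}\E_\theta F)$ to $\mathcal I$. For the main terms, let $\chi$ be the monomial corresponding to $a/b$. Expanding the Euler products gives
$$
\mathcal Z_{a,b}(\mathbf z)=\frac{\mathcal A(\mathbf z)}{\prod_{p\leq T_L}\mathcal A_p(0,0)}\ \E_\theta\Big[\chi\,\mathcal E(0,z_1)\mathcal E(0,z_2)\overline{\mathcal E(0,\bar z_3)\mathcal E(0,\bar z_4)}\Big].
$$
On our torus $|z_i\pm z_j|\asymp1/\log T$ for $i\neq j$. So at each $\mathbf z'$ the first factor, which does not depend on $a,b$, is $\ll(\log T/\log T_L)^4=e^{4L}$. We sum over the monomials by linearity, rotate the angles to absorb the shift $h$, and bound the product of the four Euler products by the mean of their fourth powers.
\end{proof}

\section{Gaussian Inequalities}\label{se:gauss}

\begin{lemma}\label{le:kahane}
Let $G_1,G_2$ be continuous centered Gaussian fields on a compact set, whose covariances differ by at most $A$. For every $\e>0$ there exists $C=C(A,\e)$ such that for all $0<\lambda\leq4$ and all finite measures $\nu$,
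$$
(1-\e)\,\E\,\psi\Big(\frac1C\int e^{\lambda G_1}\dd\nu\Big)\leq\E\,\psi\Big(\int e^{\lambda G_2}\dd\nu\Big).
$$
\end{lemma}

\begin{proof}
Kahane's inequality \cite{Kah} states that the mean of a concave function of $\int e^{\Gamma-\frac12\Var\Gamma}\dd\nu'$ does not increase when the covariance of the Gaussian field $\Gamma$ increases pointwise. Apply it to $\lambda G_2$ and $\lambda(G_1+\sqrt A\mathcal N)$, where $\mathcal N$ is an independent standard Gaussian, with $\dd\nu'=e^{\frac12\Var\lambda G_2}\dd\nu$. This gives
$$
\E\,\psi\Big(e^{\lambda\sqrt A\mathcal N-\lambda^2A}\int e^{\lambda G_1}\dd\nu\Big)\leq\E\,\psi\Big(\int e^{\lambda G_2}\dd\nu\Big).
$$
It remains to restrict the left-hand side to $\mathcal N\geq-\e^{-1/2}$.
\end{proof}

\begin{lemma}\label{le:tilt}
Let $\Gamma$ be a centered Gaussian vector and $\lambda,a_h>0$. Put $w_h=a_he^{\lambda\Gamma(h)}/(1+\sum_{h'}a_{h'}e^{\lambda\Gamma(h')})$ and $\QQ_h=w_h\PP/\E w_h$. If $\xi$ is centered and jointly Gaussian with $\Gamma$, then
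\begin{gather*}
\E_{\QQ_h}\xi=\lambda\Cov(\xi,\Gamma(h))-\lambda\sum_{h'}\E_{\QQ_h}[w_{h'}]\Cov(\xi,\Gamma(h')),\\
\E_{\QQ_h}\exp\big(s(\xi-\E_{\QQ_h}\xi)\big)\leq\exp\big(\tfrac12s^2\Var\xi\big),\qquad s\in\mathbb R.
\end{gather*}
Moreover, if $\QQ_h(-\log w_h\leq x)\geq2\beta>0$, then $\QQ_h(-\log w_h>j(x+1))\leq(1-\beta)^j$ for all $j\geq1$.
\end{lemma}

\begin{proof}
The first claim is Gaussian integration by parts. The function $w_h$ is log-concave in the Gaussian variables, and so is $w_he^{s\xi}$. By the Brascamp-Lieb inequality \cite{BL}, tilting a Gaussian measure by a log-concave function does not increase the variance of a linear form. So the second derivative of $s\mapsto\log\E_{\QQ_h}e^{s\xi}$ is at most $\Var\xi$, which gives the second claim.

For the last claim, let $V=-\log w_h+E$, where $E$ is an independent exponential variable of mean $1$. Under $\QQ_h$, the density of $V$ at $v$ is proportional to $e^{-v}\,\PP(-\log w_h\leq v)$. Since $-\log w_h$ is convex, this density is log-concave by Pr\'ekopa's theorem on marginals (see \cite{BL}). Hence $v\mapsto\QQ_h(V>v)$ is log-concave as well. It equals $1$ at $v=0$ and is at most $1-\beta$ at $v=x+1$, so it is at most $(1-\beta)^j$ at $v=j(x+1)$.
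\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E.~A\"id\'ekon. Convergence in law of the minimum of a branching random walk. {\em Ann. Probab.}, 41:1362--1426, 2013.

\bibitem{AB} L.-P. Arguin and E.~Bailey. Large deviation estimates of Selberg's central limit theorem and applications. arXiv:2202.06799.

\bibitem{ABBRS} L.-P. Arguin, D.~Belius, P.~Bourgade, M.~Radziwi\l\l, and K.~Soundararajan. Maximum of the Riemann zeta function on a short interval of the critical line. {\em Comm. Pure Appl. Math.}, 72:500--535, 2019.

\bibitem{ABR1} L.-P. Arguin, P.~Bourgade, and M.~Radziwi\l\l. The Fyodorov-Hiary-Keating conjecture. I. arXiv:2007.00988.

\bibitem{ABR2} L.-P. Arguin, P.~Bourgade, and M.~Radziwi\l\l. The Fyodorov-Hiary-Keating conjecture. II. arXiv:2307.00982.

\bibitem{AC} L.-P. Arguin and N.~Creighton. Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line. arXiv:2603.01711.

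\bibitem{AH} L.-P. Arguin and J.~Hamdan. The Fyodorov-Hiary-Keating conjecture on mesoscopic intervals. arXiv:2405.06474.

\bibitem{Baz} L.~Bazzi. Polylogarithmic independence can fool DNF formulas. {\em SIAM J. Comput.}, 38:2220--2272, 2009.

\bibitem{Bou} P.~Bourgade. Mesoscopic fluctuations of the zeta zeros. {\em Probab. Theory Related Fields}, 148:479--500, 2010.

\bibitem{BDZ} M.~Bramson, J.~Ding, and O.~Zeitouni. Convergence in law of the maximum of nonlattice branching random walk. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 52:1897--1924, 2016.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\em J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{CCK} V.~Chernozhukov, D.~Chetverikov, and K.~Kato. Central limit theorems and bootstrap in high dimensions. {\em Ann. Probab.}, 45:2309--2352, 2017.

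\bibitem{DRZ} J.~Ding, R.~Roy, and O.~Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. {\em Ann. Probab.}, 45:3886--3928, 2017.

\bibitem{FHK} Y.~V. Fyodorov, G.~A. Hiary, and J.~P. Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. {\em Phys. Rev. Lett.}, 108:170601, 2012.

\bibitem{FK} Y.~V. Fyodorov and J.~P. Keating. Freezing transitions and extreme values: random matrix theory, $\zeta(\frac12+\ii t)$ and disordered landscapes. {\em Philos. Trans. R. Soc. A}, 372:20120503, 2014.

\bibitem{Har13} A.~J. Harper. Sharp conditional bounds for moments of the Riemann zeta function. arXiv:1305.4618.

\bibitem{Har19} A.~J. Harper. On the partition function of the Riemann zeta function, and the Fyodorov-Hiary-Keating conjecture. arXiv:1906.05783.

\bibitem{HRS} W.~Heap, M.~Radziwi\l\l, and K.~Soundararajan. Sharp upper bounds for fractional moments of the Riemann zeta function. {\em Q. J. Math.}, 70:1387--1396, 2019.

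\bibitem{HS} W.~Heap and K.~Soundararajan. Lower bounds for moments of zeta and $L$-functions revisited. {\em Mathematika}, 68:1--14, 2022.

\bibitem{HY} C.~P. Hughes and M.~P. Young. The twisted fourth moment of the Riemann zeta function. {\em J. Reine Angew. Math.}, 641:203--236, 2010.

\bibitem{Kah} J.-P. Kahane. Sur le chaos multiplicatif. {\em Ann. Sci. Math. Qu\'ebec}, 9:105--150, 1985.

\bibitem{LNPZ} G.~Lambert, J.~Najnudel, E.~Paquette, and O.~Zeitouni. The mass of the critical C$\beta$E chaos. arXiv:2611.38764.

\bibitem{Naj} J.~Najnudel. On the extreme values of the Riemann zeta function on random intervals of the critical line. {\em Probab. Theory Related Fields}, 172:387--452, 2018.

\bibitem{Oui} F.~Ouimet. Convergence in law of the maximum of the Riemann zeta function on expanding intervals near the critical line. arXiv:2611.01905.

\bibitem{PZ} E.~Paquette and O.~Zeitouni. The extremal landscape for the C$\beta$E ensemble. arXiv:2209.06743.

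\bibitem{Rad} M.~Radziwi\l\l. Large deviations in Selberg's central limit theorem. arXiv:1108.5092.

\bibitem{RS} M.~Radziwi\l\l\ and K.~Soundararajan. Moments and distribution of central $L$-values of quadratic twists of elliptic curves. {\em Invent. Math.}, 202:1029--1068, 2015.

\bibitem{Raz} A.~Razborov. A simple proof of Bazzi's theorem. {\em ACM Trans. Comput. Theory}, 1, Article 3, 2009.

\bibitem{SW} E.~Saksman and C.~Webb. The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line. {\em Ann. Probab.}, 48:2680--2754, 2020.

\bibitem{Wei} F.~B. Weissler. Logarithmic Sobolev inequalities and hypercontractive estimates on the circle. {\em J. Funct. Anal.}, 37:218--234, 1980.

\end{thebibliography}

\end{document}
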